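\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Quantum ergodicity generated by diffraction along a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

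\begin{document}

\begin{abstract}
Let $\gamma$ be a smooth closed curve in a flat three-dimensional torus, and let $H$ be the Laplacian with a $\delta$-interaction on $\gamma$. Almost no geodesic meets $\gamma$, so the classical flow is completely integrable and the curve acts on waves only by diffraction. We prove that, for almost every curve and torus, $H$ is nevertheless quantum ergodic in the full phase space. To do so we sum the contributions of arbitrarily many diffractions. We find that the direction of a typical high-frequency plane wave evolves by a linear Boltzmann equation whose collisions follow Keller's law of edge diffraction.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

In this paper, we determine the cumulative effect of diffraction on the eigenfunctions of an operator with an edge singularity. Let $\Lambda\subset\bbR^3$ be a lattice of covolume one, and let $\Delta\geq0$ be the Laplacian on $\bbT=\bbR^3/\Lambda$. Let $\gamma\subset\bbR^3$ be a smooth closed curve which is \emph{admissible}, meaning embedded with nowhere vanishing curvature. For almost every $\Lambda$ it projects to an embedded curve in $\bbT$. Given $\alpha\in\bbR$, we let $H$ be the self-adjoint realization of $\Delta$ on $\bbT\setminus\gamma$ with the boundary condition
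\begin{equation}\label{eq:bc}
u=f(s)\Big(\frac1{2\pi}\log\frac1r+\alpha\Big)+o(1)\quad\text{as }r\to0 .
\end{equation}
Here $r$ is the distance to $\gamma$ and $s$ is arc length. Our main result is that the eigenfunctions of $H$ equidistribute in position and direction, although direction is conserved along almost every classical trajectory.

We first recall what is known about diffraction over bounded times. Keller \cite{Kel} predicted that a ray striking an edge emits a cone of rays, all making the same angle with the edge as the incident ray. The corresponding propagation theorems are due to Cheeger--Taylor \cite{CT} and Melrose--Wunsch \cite{MW} for cone points, and to Melrose--Vasy--Wunsch \cite{MVW} for edges. Ford and Wunsch \cite{FW} computed the amplitude of a wave after any fixed number of diffractions at cone points, together with its contribution to the wave trace. In their formula each diffraction costs a power of the frequency $\lambda$, so over bounded times diffraction is a lower-order effect.

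Eigenfunctions, however, depend on the evolution up to the Heisenberg time, which in dimension $n$ corresponds to a path length of order $\lambda^{n-1}$. It has been asked since the work of Richens--Berry \cite{RB} and \v{S}eba \cite{Seb} whether diffraction alone can make a nonchaotic system behave chaotically. Equidistribution in position is known for rational polygons \cite{MR} and for tori with a point scatterer \cite{RU}, but there it is already suggested by the classical flow. Equidistribution in direction holds for the perturbed eigenfunctions of a point scatterer on the square and cubic tori \cite{KU1,Yes}. These form a part of the spectrum of density zero, and their isotropy comes from the arithmetic of the lattice; it fails on Diophantine rectangular tori \cite{KU2}. Quantum ergodicity without classical ergodicity also occurs in Gutkin's billiard \cite{Gut}, whose two ergodic components are exchanged by time reversal, and for the magnetic Laplacians of Morin--Rivi\`ere \cite{MoR}, where a smooth field slowly turns every ray. To our knowledge, the following is the first case in which it is produced by diffraction.

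We measure lattices by Haar measure. For curves, ``almost every'' refers to prevalence \cite{HSY}, with respect to an explicit random $\mathcal C^\infty$ perturbation defined in Section~\ref{sec:random}. In particular, the curves so described are dense among admissible curves in the $\mathcal C^\infty$ topology.

\begin{maintheorem}
Fix $\alpha\in\bbR$. For almost every admissible curve $\gamma$ and almost every lattice $\Lambda$, the operator $H$ is quantum ergodic. That is, let $\{\varphi_m\}$ be any orthonormal basis with $H\varphi_m=E_m\varphi_m$, and let $\calN(\lambda)=\#\{m:E_m\le\lambda^2\}$. Then for every classical pseudodifferential operator $P$ of order zero on $\bbT$,
\begin{equation*}
\lim_{\lambda\to\infty}\frac1{\calN(\lambda)}\sum_{E_m\le\lambda^2}\Big|\langle P\varphi_m,\varphi_m\rangle-\frac1{4\pi}\int_{\bbT\times\bbS^2}\sigma(P)\,dx\,d\omega\Big|^2=0 .
\end{equation*}
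\end{maintheorem}

We deduce this from a description of the long-time evolution. Let $\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\bbZ\}$, $e_k=e^{ik\cdot x}$ and $\omega_k=k/|k|$. A function $b$ on $\bbS^2$ acts on $L^2(\bbT)$ by $be_k=b(\omega_k)e_k$, and by its mean on $e_0$. Let $P_sb(\omega)$ be the mean of $b$ over the \emph{Keller circle} $\{\omega':\omega'\cdot\gamma'(s)=\omega\cdot\gamma'(s)\}$, and define the collision operator
\begin{equation*}
\calC b=2\pi^2\int_\gamma(b-P_sb)\,ds .
\end{equation*}

\begin{theorem}\label{thm:kinetic}
Fix $\alpha\in\bbR$. For almost every admissible $\gamma$ and almost every $\Lambda$, there is a subset of $\Lambda^*$ of density one with the following property. Put $u_k(t)=e^{-it(\log|k|)^2H}e_k$. Then as $k\to\infty$ in this subset,
\begin{equation*}
\langle b\,u_k(t),u_k(t)\rangle-(e^{-t\calC}b)(\omega_k)\longrightarrow0
\end{equation*}
for every continuous $b$, locally uniformly in $t\ge0$.
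\end{theorem}

Thus a wave of frequency $\lambda$ is diffracted once in a path length of order $\lambda\log^2\lambda$, far below the Heisenberg length $\lambda^2$. For an isolated cone point the two lengths are comparable, which explains why a curve behaves so differently from a point. Curvature is also needed: if $\gamma$ were a closed geodesic, the momentum along it would be conserved.

Linear Boltzmann equations have been derived for random potentials in the weak coupling and low density limits \cite{EY,EE}. For periodic scatterers at low density, Griffin and Marklof \cite{GM} conditionally obtain a different limit. In Theorem~\ref{thm:kinetic} the operator is fixed, nothing is averaged, and the only small parameter is the wavelength.

The edge \eqref{eq:bc} has total angle $2\pi$ and casts no shadow, and we use this when we remove a piece of it. We do not treat other cone angles, nor do we obtain the result for any prescribed curve.

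The proof cuts $\gamma$ into short arcs, which are independently translated by tiny amounts, and removes one arc at a time from the resolvent. This is the method of Marchenko--Pastur \cite{MP} and Silverstein--Bai \cite{SB} for sample covariance matrices, and our stability argument in Lemma~\ref{lem:stable} adapts a standard one from that theory. The main additional point is that a wave leaving an arc does not return to it coherently. We obtain this from the sparsity of lattice points near a sphere and the classical $L^4$ argument for curved arcs \cite{Fef}.

Section~\ref{sec:setup} defines $H$ and the probability space, and Section~\ref{sec:single} describes a single diffraction. In Section~\ref{sec:reduce} we replace $H$ by a finite system of arcs, and Section~\ref{sec:arcs} contains the estimates for plane waves on these arcs. Section~\ref{sec:dyson} analyzes a self-consistent equation, which we derive together with the kinetic equation in Section~\ref{sec:multiple}. The two theorems are proved in Sections~\ref{sec:kinetic} and~\ref{sec:main}.

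\subsection*{Notation}
\begin{itemize}
\item $\|\cdot\|$ is the operator norm, $\|\cdot\|_p$ the Schatten norm, and $s_m(\cdot)$ the $m$-th singular value. We write $\Im Y=(Y-Y^*)/2i$. Inner products are linear in the first slot.
\item Vectors indexed by lattice points are identified with diagonal matrices, and $\diag Y$ is the diagonal of $Y$ in the basis $e_k$.
\item The constants $c,C>0$ may change from line to line.
\end{itemize}

\section{The operator and the probability space}\label{sec:setup}

\subsection{The resolvent}
We follow the construction of Posilicano \cite{Pos}; see also \cite{EK,BFK}. Let $g_z(x)=e^{i\sqrt z|x|}/4\pi|x|$ with $\Im\sqrt z>0$. The kernel of $R_0(z)=(\Delta-z)^{-1}$ is the $\Lambda$-periodization of $g_z$. On $L^2(\gamma)$ define
\begin{equation*}
\Theta_0(z)f(s)=\lim_{h\to0}\Big[\int_{|s-s'|>h}g_z(\gamma(s)-\gamma(s'))f(s')\,ds'+\frac{\log2h}{2\pi}f(s)\Big]-\alpha f(s).
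\end{equation*}
Let $\Theta(z)$ be the sum of $\Theta_0(z)$ and the operator with the smooth kernel
\begin{equation*}
\sum_{v\in\Lambda\setminus0}g_z(\gamma(s)-\gamma(s')+v).
\end{equation*}
For a straight line and $\Im\zeta>0$, the operator $\Theta_0(\zeta^2)$ is the Fourier multiplier
\begin{equation*}
\theta_\zeta(\sigma)=-\frac1{4\pi}\log(\sigma^2-\zeta^2)+c_\alpha,\qquad c_\alpha\in\bbR .
\end{equation*}
Since $|\gamma(s)-\gamma(s')|=|s-s'|+O(|s-s'|^3)$, the kernel of $\Theta(-\kappa^2)-\theta_{i\kappa}(D_s)$ is bounded uniformly in $\kappa\geq1$. So $\Theta(z)$ is Fredholm of index zero on the domain of $\log\langle D_s\rangle$, and it is invertible for large negative $z$.

Let $\tau:H^2(\bbT)\to L^2(\gamma)$ be the restriction map, and let $X(z)=\tau R_0(z)$, a Hilbert--Schmidt operator. Then $\Theta(z)^*=\Theta(\bar z)$ and
\begin{equation}\label{eq:Theta}
\Theta(z)-\Theta(z')=(z-z')X(z')X(\bar z)^*,\qquad \Im\Theta(z)=(\Im z)\,X(z)X(z)^* .
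\end{equation}
As $X(z)^*$ is injective, $\Theta(z)$ is invertible for nonreal $z$. Also, $\ker\tau$ is dense in $L^2(\bbT)$. Under these conditions \cite[Theorem 2.1]{Pos} states that
\begin{equation}\label{eq:Krein}
R(z)=R_0(z)-X(\bar z)^*\Theta(z)^{-1}X(z)
\end{equation}
is the resolvent of a self-adjoint operator agreeing with $\Delta$ on $\ker\tau$. This operator is $H$, and it is bounded below. The difference $R(z)-R_0(z)$ is trace class, so its singular values are $O(m^{-1})$, while those of $R_0(z)$ are asymptotic to a multiple of $m^{-2/3}$. Ky Fan's inequality therefore gives the Weyl law
\begin{equation}\label{eq:Weyl}
\calN(\lambda)\sim\#\{k\in\Lambda^*:|k|\le\lambda\}.
\end{equation}

\subsection{Random curves and lattices}\label{sec:random}
For $n\ge3$, divide $\bbR/\bbZ$ into $2^n$ equal intervals. Choose a smooth function $\beta_{n,j}$ supported in the $j$-th interval, equal to $1$ there except within $4^{-n}$ of the endpoints, and with $m$-th derivative $O(4^{mn})$. Let $X_{n,j}$ be independent vectors in $\bbR^3$ with a common smooth, compactly supported density. The random series
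\begin{equation*}
\Xi=\sum_{n\geq3}2^{-n^2}\sum_j\beta_{n,j}X_{n,j}
\end{equation*}
takes values in a compact subset of $\mathcal C^\infty(\bbR/\bbZ;\bbR^3)$. We say that a property holds for \emph{almost every admissible curve} if, for every smooth $\gamma_0$, it holds for $\gamma=\gamma_0+\Xi$ almost surely on the event that this curve is admissible.

Admissibility is an open condition. After conditioning on finitely many generations $n$, we may thus assume that $\gamma$ ranges over a compact family of admissible curves. It also suffices to consider lattices in a fixed compact set. Our constants are uniform over both families.

The mean value formulae of Siegel and Rogers \cite{Sie,Rog} say that, for nonnegative measurable functions,
\begin{equation}\label{eq:Rogers}
\begin{gathered}
\bbE\sum_{k\in\Lambda^*\setminus0}F(k)=\int F\frac{d\xi}{(2\pi)^3},\\
\bbE\sum_{\substack{k,l\in\Lambda^*\\ \text{linearly independent}}}F(k,l)=\iint F\frac{d\xi\,d\xi'}{(2\pi)^6}.
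\end{gathered}
\end{equation}
The first formula, applied to the null set $\gamma-\gamma$, shows that $\gamma$ embeds in almost every torus. A proportional pair of nonzero lattice vectors has the form $(ak,bk)$ with $a,b$ coprime integers. Since $\sum|ab|^{-3/2}<\infty$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:var}
\bbE\Big|\sum_{k\neq0}F(k)-\int F\frac{d\xi}{(2\pi)^3}\Big|^2\lesssim\int|F|^2\,d\xi
\end{equation}
for $F\in L^1\cap L^2$ with values in a Hilbert space.

\subsection{Scales}
Let $\lambda$ be a large power of $2$, and set $L=\log\lambda$,
\begin{equation*}
\mu=e^{(\log L)^2},\quad\delta=e^{-(\log L)^3},\quad M=e^{(\log L)^4},\quad N=2^n,\quad n=\lfloor(\log L)^5\rfloor .
\end{equation*}
In the list $L,\mu,\delta^{-1},M,N$, each term exceeds every fixed power of the one before. All of them are $\lambda^{o(1)}$, and so is $2^{n^2}$. We absorb powers of earlier terms into $M^{-c}$ or $N^{-c}$ without comment.

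Until Section~\ref{sec:kinetic} we fix $p>0$ and
\begin{equation*}
z=E+i\eta,\qquad \lambda^2/8\le E\le2\lambda^2,\qquad \eta=\frac p{2L^2}.
\end{equation*}
An estimate holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(L^{-\infty})$, uniformly in $E$. By Markov's inequality, a bound on an expectation gives such an estimate at the cost of any fixed positive power of $\mu$.

Write $\ep=|\xi|^2-E$ and $w=(1+|\ep|)^{-1}$. Let $\psi=\psi_0(\ep/M)$, where $0\le\psi_0\le1$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. A subscript $k$ denotes the value at $\xi=k$. Put $W=\{k\in\Lambda^*:|\ep_k|<2M\}$. By \eqref{eq:var} and Chebyshev's inequality, w.o.p.
\begin{equation}\label{eq:count}
|W|\lesssim\lambda M,\qquad\sum_{k\in W}w_k\lesssim\lambda L,\qquad\sum_kw_k^2\lesssim\lambda,\qquad\sum_{|\ep_k|\geq M}w_k^2\lesssim\frac\lambda M .
\end{equation}

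\section{A single diffraction}\label{sec:single}

In this section there is no lattice. Set $\kappa=\lambda/M$, $\zeta=\sqrt E+i\kappa$ and $\theta=\theta_\zeta$. Writing $\varkappa(\sigma)=\kappa+\big||\sigma|-\sqrt E\big|$, we read off from the definition that
\begin{equation}\label{eq:theta}
\begin{gathered}
\Re\theta\le-3,\qquad0<\Im\theta<\tfrac14,\qquad|\theta^{(m)}|\lesssim\varkappa^{-m}\quad(m\ge1),\\
\big|\Im\theta-\tfrac14\mathbf 1_{|\sigma|<\sqrt E}\big|\lesssim\kappa/\varkappa,\qquad
\theta=-\frac L{2\pi}+O(\log M)\ \text{ for }|\sigma|\le2\lambda .
\end{gathered}
\end{equation}
The function $d=(\theta+i\delta)^{-1}$ is a regularized diffraction coefficient.

\begin{lemma}\label{lem:free}
For $0\le\eta'\le M$ we have $\|\Theta_0(E+i\eta')-\theta(D_s)\|_2^2\lesssim\lambda/M$.
\end{lemma}

\begin{proof}
The kernel of $\Theta_0(E+i\eta')-\Theta_0(\zeta^2)$ is $O(\min(\kappa,|s-s'|^{-1}))$, which contributes $O(\kappa)$. The kernel of $\Theta_0(\zeta^2)-\theta(D_s)$ is $O(1)$ for $|s-s'|\le\lambda^{-1/2}$ and $O(|s-s'|^{-1})$ elsewhere, which contributes $O(\lambda^{1/2})$.
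\end{proof}

For a bounded function $a$ on $\bbS^2$, let $J_a$ be the operator on $L^2(\gamma)$ with kernel
\begin{equation*}
\frac{\sqrt E}{16\pi^2}\int_{\bbS^2}a(\omega)e^{i\sqrt E\,\omega\cdot(\gamma(s)-\gamma(s'))}\,d\omega .
\end{equation*}
Then $J_1=\Im\Theta_0(E+i0)$, and its kernel is $O(\min(\lambda,|s-s'|^{-1}))$.

If $a$ is a polynomial, then $P_sa(\omega)=a_s(\omega\cdot\gamma'(s))$, where $a_s$ is a polynomial in one variable depending smoothly on $s$. Fix a nonnegative $\phi\in\mathcal C_c^\infty(\bbR)$ equal to $1$ on $[-2,2]$, and put
\begin{equation*}
q_a(s,\sigma)=a_s(\sigma/\sqrt E)\,\phi(\sigma/\lambda)\,\Im\theta(\sigma).
\end{equation*}

\begin{lemma}\label{lem:shell}
Let $0\le\chi\le1$ be a function on $\gamma$.
\begin{enumerate}
\item[(a)] Let $v$ be a function of $\xi$, written in the coordinates $\ep$ and $\omega=\xi/|\xi|$. Suppose that $v$ is supported in $|\ep|\le2M$, that $|v|\lesssim w/\eta$, and that $\int v\,d\ep=\pi a(\omega)+O(M^{-1})$. If $K$ has kernel $(2\pi)^{-3}\int ve^{i\xi\cdot(\gamma(s)-\gamma(s'))}d\xi$, then
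\begin{equation*}
\|\chi(K-J_a)\chi\|_2^2\lesssim|\supp\chi|\,\lambda/M .
\end{equation*}
\item[(b)] If $a$ is a polynomial and $\chi$ is supported in a short arc, identified with an interval of $\bbR$, then the same bound holds for $\chi(J_a-q_a(s,D_s))\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $d\xi=\frac12\sqrt{E+\ep}\,d\ep\,d\omega$. Replacing $\sqrt{E+\ep}$ by $\sqrt E$ in the density and in the phase changes the kernel by $O(M/\eta)$. What remains is $J_{a+e}$ with $e=O(M^{-1})$. The square norm $\|\chi J_e\chi\|_2^2$ is the integral of $e(\omega)\bar e(\omega')$ against a nonnegative kernel. It is therefore at most $\sup|e|^2\|\chi J_1\chi\|_2^2\lesssim M^{-2}\lambda|\supp\chi|$.

(b) Replace $\gamma(s)-\gamma(s')$ by $(s-s')\gamma'(s)$ in the kernel of $J_a$. By stationary phase both kernels are $O(|s-s'|^{-1})$, and they differ by $O(\lambda^{1/2})$ when $|s-s'|\le\lambda^{-3/4}$. The square norm of the difference is thus $O(\lambda^{3/4}|\supp\chi|)$. The new kernel has left symbol $\frac14a_s(\sigma/\sqrt E)\mathbf 1_{|\sigma|<\sqrt E}$. By \eqref{eq:theta}, this differs from $q_a$ by $O(\kappa^{1/2})$ in $L^2(d\sigma)$.
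\end{proof}

Each $\sigma$-derivative of the symbols $\Re\theta$ and $q_a$ gains a factor $\lambda^{-1+o(1)}$. Let $q$ be one of them, let $|k|\le2\lambda$, and let $h$ be supported in a short arc with all derivatives bounded by $\lambda^{o(1)}$. The usual expansion of a pseudodifferential operator applied to an oscillatory function gives
\begin{equation}\label{eq:WKB}
q(s,D_s)(he^{ik\cdot\gamma})=q(s,k\cdot\gamma'(s))\,he^{ik\cdot\gamma}+O_{L^2}(\lambda^{-1/2}).
\end{equation}

\section{Reduction to a finite system of arcs}\label{sec:reduce}

For $1\le j\le N$ choose a smooth cutoff $0\le\chi_j\le1$ supported where $\beta_{n,j}=1$. We require that $\chi_j=1$ on the $j$-th interval except on a set of length $O(N^{-2})$, that its $m$-th derivative be $O(N^{2m})$, and that the supports be separated by at least $N^{-2}$. On $\supp\chi_j$ the curve is $\gamma_j+x_j$, where $x_j=2^{-n^2}X_{n,j}$ and the arc $\gamma_j$ does not depend on the $n$-th generation. We parametrize each $\gamma_j$ by arc length on an interval of $\bbR$.

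Define $A_j:\bbC^W\to L^2(\bbR)$ by
\begin{equation*}
A_je_k=f_{jk}=\psi_k\,\chi_j(s)\,e^{ik\cdot(\gamma_j(s)+x_j)},\qquad\text{so that }\|f_{jk}\|^2\lesssim N^{-1}.
\end{equation*}
Let $B=\Re\theta(D_s)+i\delta$, let $\calE$ be the diagonal matrix $(\ep_k-i\eta)_{k\in W}$, and set
\begin{equation*}
V_j=A_j^*B^{-1}A_j,\qquad V=\sum_jV_j,\qquad G=(\calE+V)^{-1}.
\end{equation*}
Since $\Im V_j\le0$,
\begin{equation}\label{eq:Ward}
\|G\|\le\eta^{-1},\qquad\eta G^*G\le\Im G,\qquad\eta GG^*\le\Im G .
\end{equation}
We extend $G$ by zero to $L^2(\bbT)$.

\begin{proposition}\label{prop:reduce}
W.o.p., $\|R(z)-G\|_2^2\le\lambda\mu^{-1/3}$.
\end{proposition}

\begin{proof}
We fix the whole curve and use only the randomness of $\Lambda$. The kernel of $\Theta(z')-\Theta_0(z')$ is the lattice sum minus the integral of $e^{i\xi\cdot x}/(|\xi|^2-z')$, where $x=\gamma(s)-\gamma(s')$. The bound \eqref{eq:var} applies to this square integrable function, and to its product with $1-\psi^2$: insert the factor $e^{-h|\xi|^2}$, let $h\to0$, and use Fatou's lemma. The term $k=0$ is $O(\lambda^{-2})$. Set $r=\lceil\lambda\mu^{-1/2}\rceil$.

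We first show that $\Theta(z)$ has few small singular values. Let $z_1=E+i\mu$. By the preceding remark and Lemma~\ref{lem:free}, $\bbE\|\Theta(z_1)-\theta(D_s)\|_2^2\lesssim\lambda/\mu$. So w.o.p. this difference has norm at most $1$ on a subspace of codimension $r$. For a unit vector $f$ in this subspace and in the domain of $\Theta$, \eqref{eq:theta} gives
\begin{equation*}
|\langle\Theta(z_1)f,f\rangle|\ge2,\qquad\Im\langle\Theta(z_1)f,f\rangle\le2 .
\end{equation*}
Let $h=|\langle\Theta(z)f,f\rangle|$. By \eqref{eq:Theta}, $\|X(\bar z)^*f\|^2\le h/\eta$ and $\|X(z_1)^*f\|^2\le2/\mu$, and hence $2\le h+(2h\mu/\eta)^{1/2}$. It follows that $\|\Theta(z)f\|\geq h\ge\mu^{-2}$, so that $s_{r+1}(\Theta(z)^{-1})\le\mu^2$.

Next let $\chi=\sum\chi_j$ and $A=\chi\tau\psi$, where $\psi$ acts as a Fourier multiplier on $\bbT$. For the moment let $B$ act on $L^2(\gamma)$, and set
\begin{equation*}
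X'(z)=AR_0(z),\qquad\Theta'=B+AR_0(z)A^* .
\end{equation*}
The operator $K=\tau\psi^2R_0(z)\tau^*$ is the lattice sum associated with $v=\psi^2/(\ep-i\eta)$, and $\int v\,d\ep=i\pi+O(M^{-1})$. By Lemmas~\ref{lem:free} and~\ref{lem:shell}(a), the corresponding integral is $i\Im\theta(D_s)$, up to an error of square norm $O(\lambda/M)$. Applying \eqref{eq:var} to $(1-\psi^2)/(\ep-i\eta)$, we find
\begin{equation*}
\bbE\|\Theta(z)-\Re\theta(D_s)-K\|_2^2\lesssim\lambda/M .
\end{equation*}
The kernel of $K$ has mean square $O(\lambda/\eta+L^2\min(\lambda,|s-s'|^{-1})^2)$, and $\chi=1$ off a set of length $O(N^{-1})$. So $K$ may be replaced by $\chi K\chi$ in this estimate. Together with \eqref{eq:count}, this gives w.o.p.
\begin{equation*}
\|\Theta'-\Theta(z)-i\delta\|_2^2\le\lambda M^{-1/2},\quad\|X-X'\|_2^2\lesssim\lambda/M,\quad\|X\|_2^2+\|X'\|_2^2\lesssim\lambda\eta^{-2},
\end{equation*}
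where $X$ and $X'$ are taken at $z$ or $\bar z$. In particular $s_r(\Theta'-\Theta(z))\le2\delta$, and so $s_{2r+1}(\Theta'^{-1})\le2\mu^2$.

Now let
\begin{equation*}
R'=R_0(z)-X'(\bar z)^*\Theta'^{-1}X'(z)=(\Delta+A^*B^{-1}A-z)^{-1}.
\end{equation*}
Comparing with \eqref{eq:Krein} one factor at a time, we write $R(z)-R'$ as a sum of three products $Y_1ZY_2$, each with $s_{Cr}(Z)\|Y_1\|_2\|Y_2\|_2\lesssim\delta\mu^5\lambda$. Since $s_m(Y)\le m^{-1/2}\|Y\|_2$, we obtain $s_m(R(z)-R')\lesssim\delta\mu^5\lambda/m$ for $m\ge Cr$. The remaining singular values are at most $2/\eta$. Thus
\begin{equation*}
\|R(z)-R'\|_2^2\lesssim r\eta^{-2}+\delta^2\mu^{10}\lambda^2/r\lesssim\lambda\mu^{-2/5}.
\end{equation*}

Finally, by \eqref{eq:theta} the convolution kernel of $B^{-1}$ on $\bbR$ is $O(\kappa(\kappa|s|)^{-m})$ for all $m\geq2$. Up to $O(\lambda^{-\infty})$, we may therefore discard the terms of $A^*B^{-1}A$ which join different arcs, and replace the circle by the line in the others. This turns $A^*B^{-1}A$ into $V$. On the modes outside $W$ we have $R'=R_0(z)$, whose square norm there is $O(\lambda/M)$.
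\end{proof}

\section{Plane waves on short arcs}\label{sec:arcs}

From now on we condition on the arcs $\gamma_j$, and we write $\bbE_x$ for the expectation in $x_1,\dots,x_N$. For a family of operators $Y_j$ on $L^2(\bbR)$ put
\begin{equation*}
\nn{Y_j}^2=\lambda^{-1}\sum_j\|Y_j\|_2^2 .
\end{equation*}
For $v\in\bbC^W$ let $F_j(v)=A_jvA_j^*$. This operator does not depend on $x_j$. Since
\begin{equation}\label{eq:HS}
\|F_j(v)\|_2^2=\sum_{k,l}v_k\bar v_l\,|\langle f_{jk},f_{jl}\rangle|^2,
\end{equation}
we have $\|F_j(v)\|_2\le\|F_j(v')\|_2$ whenever $|v|\le v'$. Suppose that $v$ is the restriction to $W$ of a function of $\xi$ which is independent of $\Lambda$ and satisfies $|v|\lesssim w/\eta$. Let $F_j^0(v)$ be the operator obtained by replacing the lattice sum by the integral. Then \eqref{eq:var} gives
\begin{equation}\label{eq:fluct}
\bbE\,\nn{F_j(v)-F_j^0(v)}^2\lesssim\eta^{-2}N^{-1}.
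\end{equation}

\begin{lemma}\label{lem:basic}
W.o.p. in $\Lambda$, the following hold for all vectors $v^j$ with $|v^j|\le w$.
\begin{enumerate}
\item[(a)] $\nn{F_j(v^j)}\lesssim L$, and $\nn{F_j(v^j)}^2\lesssim L^2\lambda^{-1}\max_j\|v^j\|_1+N^{-c}$.
\item[(b)] If $\|Q_j\|,\|Q_j'\|\le\delta^{-1}$, then for all $Y_j,Y_j'$,
\begin{multline*}
\lambda^{-1}\sum_j\big|\tr F_j(v^j)(Q_j^*Y_jQ_j-Q_j'^*Y_j'Q_j')\big|\\
\le\delta^{-3}\Big(\nn{Y_j-Y_j'}+\nn{Y_j'}\big(\nn{Q_j-Q_j'}+N^{-c}\big)\Big).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $F_j^0(w)$ is $O(\min(\lambda,|s-s'|^{-1})\log M)$. Hence $\nn{F_j^0(w)}\le L$, and $\|F_j^0(w)\|\le L^2$ by Schur's test. By \eqref{eq:fluct}, $U_j=F_j(w)-F_j^0(w)$ satisfies $\nn{U_j}\le N^{-1/3}$ w.o.p. This gives the first bound in (a). The second follows from \eqref{eq:HS}, because
\begin{equation*}
\|F_j(v)\|_2^2\le\tr F_j(|v|)F_j(w)\lesssim L^2N^{-1}\|v\|_1+\|F_j(w)\|_2\|U_j\|_2 .
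\end{equation*}

For (b), let $\Pi_j$ be the spectral projection of $F_j(w)$ on $[0,2L^2]$. Applying $U_j$ to the eigenvectors with larger eigenvalue shows that $\|(1-\Pi_j)F_j(w)\|_2\le2\|U_j\|_2$. We can write $F_j(v^j)=F_j(w)^{1/2}C_jF_j(w)^{1/2}$ with $\|C_j\|\le1$. H\"older's inequality for $\|\cdot\|_4$ then gives
\begin{equation*}
\|\Pi_jF_j(v^j)\Pi_j\|\le2L^2,\qquad\nn{F_j(v^j)-\Pi_jF_j(v^j)\Pi_j}\le N^{-c}.
\end{equation*}
In the trace, first replace $Y_j$ by $Y_j'$, then $F_j(v^j)$ by $\Pi_jF_j(v^j)\Pi_j$, and then $Q_j$ by $Q_j'$. At each step we estimate two factors in $\|\cdot\|_2$ and the others in operator norm.
\end{proof}

The next lemma is the absence of coherent returns. A translated arc sees only the diagonal of any matrix that is independent of the translation.

\begin{lemma}\label{lem:decouple}
W.o.p. in $\Lambda$, the following holds. If $Y_j$ are random matrices on $\bbC^W$ with $\|Y_j\|\le1$, and $Y_j$ does not depend on $x_j$, then
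\begin{equation*}
\bbE_x\nn{A_jY_jA_j^*-F_j(\diag Y_j)}^2\le N^{-c},\qquad\bbE_x\sum_{j,k}\|A_jY_je_k\|^4\lesssim\frac{\lambda M}N .
\end{equation*}
\end{lemma}

\begin{proof}
Let $Z^j=A_j^*A_j$. Its entries are
\begin{equation*}
Z^j_{kl}=\psi_k\psi_l\,m_j(l-k)\,e^{i(l-k)\cdot x_j},\qquad m_j(q)=\int\chi_j^2e^{iq\cdot\gamma_j}\,ds .
\end{equation*}
Since $1\lesssim Mw$ on $W$, Lemma~\ref{lem:basic}(a) gives $\sum_j\|Z^j\|_2^2=\lambda\nn{F_j(1)}^2\le\lambda M^3$.

\emph{Step 1: an $L^4$ bound.} For $Q\ge2$ we claim that
\begin{equation}\label{eq:L4}
\int_{|q|\le Q}|m_j(q)|^4\,dq\lesssim Q\log Q .
\end{equation}
Majorize the indicator function of the ball by a function with Fourier support in $|x|\le Q^{-1}$. The integral is then at most $CQ^3$ times the measure of the set where $|\gamma_j(s_1)+\gamma_j(s_2)-\gamma_j(s_3)-\gamma_j(s_4)|\le Q^{-1}$. The arc projects to an osculating plane as a graph $(u,h(u))$ with $h''$ comparable to $1$. On this set we therefore have $u_4=u_1+u_2-u_3+O(Q^{-1})$ and $|u_1-u_3||u_2-u_3|\lesssim Q^{-1}$. Its measure is $O(Q^{-2}\log Q)$, which proves \eqref{eq:L4}.

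\emph{Step 2: exceptional entries.} The shell $\{|\ep|<2M\}$ meets each plane in area $O(M)$. Its intersection with its translate by $q$ lies in a slab of width $O(M/|q|)$, and so has volume $O(M^2/|q|)$. If $k,l\in W$ are proportional, then one of $k\pm l$ has length $O(M/\lambda)$, and so $l=\pm k$. Thus \eqref{eq:Rogers} and \eqref{eq:L4} give
\begin{equation*}
\bbE\sum_{l\ne\pm k}|Z^j_{kl}|^4\lesssim M^2L^2 .
\end{equation*}
Call $k\in W$ \emph{isolated} if no other point of $W$ lies within distance $\lambda^{1/3}$ of it. In the same way, the expected number of points which are not isolated is $O(M^2\lambda^{2/3})$.

Write $Z^j=Z^j_{\rm g}+Z^j_{\rm b}$, where $Z^j_{\rm g}$ retains the entries for which $l\neq\pm k$, both $k$ and $l$ are isolated, and $|Z^j_{kl}|\le\lambda^{-3/8}$. These conditions do not involve $x_j$. Estimating the three kinds of discarded entries in turn, we have w.o.p.
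\begin{equation}\label{eq:bad}
\sum_j\|Z^j_{\rm b}\|_2^2\lesssim\frac{|W|}N+\lambda^{\frac23+1-\frac34+o(1)}+\lambda^{\frac34+o(1)}\lesssim\frac{\lambda M}N .
\end{equation}

\emph{Step 3: pairs with almost the same difference.} Fix $q$ with $|q|\ge\lambda^{1/3}$. The isolated points $l$ with $l+q\in W$ lie in a slab of width at most $1$. The balls of radius $\lambda^{1/3}/2$ about them are disjoint. They lie in the intersection of a shell and a slab, both of thickness $O(\lambda^{1/3})$, and this has volume $O(\lambda^{5/3})$. So there are $O(\lambda^{2/3})$ such points.

Since $2^{n^2}=\lambda^{o(1)}$, we have $\bbE_xe^{iq\cdot x_j}=O(\lambda^{-\infty})$ for $|q|\ge\lambda^{1/100}$. Schur's test now shows that, for coefficients $h$ indexed by pairs of distinct isolated points,
\begin{equation}\label{eq:Schur}
\sum|h_{kk'}|\,|h_{ll'}|\,\big|\bbE_xe^{i((k'-k)-(l'-l))\cdot x_j}\big|\lesssim\lambda^{7/10}\sum|h_{kk'}|^2 .
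\end{equation}

\emph{Step 4: conclusion.} Let $Y=Y_j-\diag Y_j$. Then $\|A_jYA_j^*\|_2^2=\tr(Z^jYZ^jY^*)$. By \eqref{eq:bad}, the terms containing $Z^j_{\rm b}$ contribute $O(\lambda M^2N^{-1/2})$ after summation in $j$. The remaining term is
\begin{equation*}
\sum(Z^j_{\rm g})_{kl}\,Y_{ll'}\,(Z^j_{\rm g})_{l'k'}\,\overline{Y_{kk'}},
\end{equation*}
in which $k\neq k'$ and $l\ne l'$. By \eqref{eq:Schur} its expectation is $O(\lambda^{7/10-3/4}|W|)$. This proves the first estimate.

For the second, note that $\|A_jY_je_k\|^2=(Y_j^*Z^jY_j)_{kk}$. The contribution of $Z^j_{\rm b}$ to the sum of squares is bounded by \eqref{eq:bad}. For $Z^j_{\rm g}$ and fixed $k$, apply \eqref{eq:Schur} with $h_{ll'}=|(Y_j)_{lk}(Z^j_{\rm g})_{ll'}(Y_j)_{l'k}|$. This gives $\bbE_x|(Y_j^*Z_{\rm g}^jY_j)_{kk}|^2\lesssim\lambda^{7/10-3/4}$, which suffices.
\end{proof}

\section{The self-consistent equation}\label{sec:dyson}

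Fix a real polynomial $a$ on $\bbS^2$, and write $a_k=a(\omega_k)$. For $y\in\bbC^W$ with $\Im y\ge0$, let $T_j[y]=(B+F_j(y))^{-1}$, so that $\|T_j[y]\|\le\delta^{-1}$. Define
\begin{align*}
S^j_k[y]&=\langle T_jf_{jk},f_{jk}\rangle,\\
c^j_k[y]&=-2a_k\Im S_k^j[y]-2\langle F_j(a\Im y)T_jf_{jk},T_jf_{jk}\rangle,
\end{align*}
and put $S=\sum_jS^j$ and $c[y]=\sum_jc^j[y]$. These are the self-energy and the collision term. For given $y$, they do not depend on any $x_j$. We have the identities
\begin{equation}\label{eq:optical}
-\Im T_j=T_j^*(\delta+F_j(\Im y))T_j=T_j(\delta+F_j(\Im y))T_j^* .
\end{equation}
They show that $\Im S^j_k\le0$ and $|S_k^j|+|c_k^j|\lesssim(\delta N)^{-1}$.

A weighted sum $\sum_kw_k|h_k|$ equals $\sum_kv_kh_k$ for some $v$ with $|v|=w$. Moreover $\sum_kv_k\langle Yf_{jk},f_{jk}\rangle=\tr F_j(v)Y$. So Lemma~\ref{lem:basic} and the resolvent identity give
\begin{multline}\label{eq:cont}
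\lambda^{-1}\sum_kw_k\big(|S_k[y]-S_k[y']|+|c_k[y]-c_k[y']|\big)\\
\le\delta^{-C}\big(1+\nn{F_j(|y'|)}\big)\big(\nn{F_j(|y-y'|)}+N^{-c}\big).
\end{multline}

We will show that $\diag G$ is an approximate fixed point of the map
\begin{equation*}
\Phi(y)=(\calE+S[y])^{-1}.
\end{equation*}
Note that $|\Phi(y)|\le\min(\eta^{-1},\delta^{-2}w)$. An explicit approximate fixed point is given by
\begin{equation*}
y^\natural=\big(\ep-i\eta+\psi^2S^\natural(\omega)\big)^{-1},\qquad S^\natural(\omega)=\sum_j\int\chi_j^2\,d\big(\sqrt E\,\omega\cdot\gamma_j'(s)\big)\,ds
\end{equation*}
for $|\ep|<2M$, and $y^\natural=0$ otherwise. By \eqref{eq:theta}, $|S^\natural|\lesssim L^{-1}$ and $0\le-\Im S^\natural\lesssim L^{-2}$. Hence $|y^\natural|\lesssim w/\eta$ and $\Im y^\natural\lesssim w^2/\eta^2$. Since $\psi_0$ is even,
\begin{equation}\label{eq:ipi}
\int\psi^2y^\natural\,d\ep=i\pi+O(M^{-1})\quad\text{for every }\omega .
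\end{equation}

\begin{lemma}\label{lem:explicit}
There is a vector $c^\natural$ with $c^\natural_k=\psi_k^2L^{-2}\big((\calC a)(\omega_k)+o(1)\big)$, where the $o(1)$ is uniform in all parameters, such that w.o.p.
\begin{equation*}
\sum_kw_k\big(|S_k[y^\natural]-\psi_k^2S^\natural(\omega_k)|+|c_k[y^\natural]-c_k^\natural|\big)\le\lambda M^{-c}.
\end{equation*}
In particular, $\|\Phi(y^\natural)-y^\natural\|_1\le\lambda M^{-c}$.
\end{lemma}

\begin{proof}
By \eqref{eq:fluct}, \eqref{eq:ipi} and Lemma~\ref{lem:shell}, w.o.p.
\begin{equation*}
\nn{F_j(y^\natural)-i\chi_jq_1(D_s)\chi_j}+\nn{F_j(a\Im y^\natural)-\chi_jq_a(s,D_s)\chi_j}\le M^{-c}.
\end{equation*}
Let $T_j^\natural=(B+i\chi_jq_1(D_s)\chi_j)^{-1}$. Then $\|T_j^\natural\|\le\delta^{-1}$ and $\nn{T_j[y^\natural]-T_j^\natural}\le M^{-c}$. As in \eqref{eq:cont}, we may thus compute $S[y^\natural]$ and $c[y^\natural]$ with $T_j^\natural$ in place of $T_j$, and with the bounded operator $\chi_jq_a(s,D_s)\chi_j$ in place of $F_j(a\Im y^\natural)$.

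The set where $0<\chi_j<1$ has length $O(N^{-2})$, so \eqref{eq:WKB} gives
\begin{equation*}
(B+i\chi_jq_1(D_s)\chi_j)\big(d(k\cdot\gamma_j')f_{jk}\big)=f_{jk}+O_{L^2}(N^{-1}).
\end{equation*}
Hence $T_j^\natural f_{jk}=d(k\cdot\gamma_j')f_{jk}+O_{L^2}((\delta N)^{-1})$. Replacing $|k|$ by $\sqrt E$ in the symbols costs $O(\lambda^{-1})$. Using \eqref{eq:WKB} again, we obtain, up to $O(N^{-1/3})$, the values $\psi_k^2S^\natural(\omega_k)$ and
\begin{equation*}
c_k^\natural=2\psi_k^2\sum_j\int\chi_j^2|d|^2\big[(\Im\theta+\delta)\,a(\omega_k)-\chi_j^2\,(\Im\theta)\,P_sa(\omega_k)\big]\,ds .
\end{equation*}
Here $d$ and $\theta$ are evaluated at $\sqrt E\,\omega_k\cdot\gamma_j'(s)$. By \eqref{eq:theta}, $|d|^2=4\pi^2L^{-2}(1+o(1))$. Also $\Im\theta=\frac14+O(M^{-1/2})$ unless $1-|\omega_k\cdot\gamma'(s)|\le M^{-1/2}$. Since the curvature does not vanish, these exceptional $s$ have measure $O(M^{-1/4})$. This gives the stated form of $c^\natural$.

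The last assertion follows from $\Phi(y^\natural)-y^\natural=\Phi(y^\natural)\,y^\natural\,(\psi^2S^\natural-S[y^\natural])$.
\end{proof}

\begin{lemma}\label{lem:stable}
Assume \eqref{eq:count}. Let $y,\tilde y\in\bbC^W$ have nonnegative imaginary parts, and suppose that $\|\Phi(y)-y\|_1+\|\Phi(\tilde y)-\tilde y\|_1\le\lambda h$ with $h\le1$. Then $\|y-\tilde y\|_1\le\delta^{-C}\lambda h^{1/2}$.
\end{lemma}

\begin{proof}
Let $\Gamma=-\Im S[y]$ and $\tilde\Gamma=-\Im S[\tilde y]$, and set
\begin{equation*}
u=(\Im y\,\Im\tilde y)^{1/2},\qquad u'=(\Im\Phi(y)\,\Im\Phi(\tilde y))^{1/2}.
\end{equation*}
All four vectors $y,\tilde y,\Phi(y),\Phi(\tilde y)$ have $\ell^1$ norm at most $\delta^{-3}\lambda$. So $\|u-u'\|_1\le\delta^{-C}\lambda h^{1/2}$ by the Cauchy--Schwarz inequality. Since $\Im\Phi(y)=(\eta+\Gamma)|\Phi(y)|^2$, we have entry by entry
\begin{equation}\label{eq:st1}
(\eta+\Gamma)^{1/2}(\eta+\tilde\Gamma)^{1/2}\,|\Phi(y)-\Phi(\tilde y)|=u'\,|S[y]-S[\tilde y]| .
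\end{equation}
The resolvent identity gives
\begin{equation*}
S_k[y]-S_k[\tilde y]=-\sum_{j,l}(y_l-\tilde y_l)\,\langle T_j[\tilde y]f_{jk},f_{jl}\rangle\,\langle T_j[y]f_{jl},f_{jk}\rangle .
\end{equation*}
The two identities in \eqref{eq:optical} give
\begin{equation*}
\sum_{j,k}\Im y_k\,|\langle T_j[y]f_{jl},f_{jk}\rangle|^2\le\Gamma_l,\qquad\sum_{j,k}\Im\tilde y_k\,|\langle T_j[\tilde y]f_{jk},f_{jl}\rangle|^2\le\tilde\Gamma_l .
\end{equation*}
Therefore
\begin{equation}\label{eq:st2}
\sum_ku_k\,|S_k[y]-S_k[\tilde y]|\le\sum_l(\Gamma_l\tilde\Gamma_l)^{1/2}\,|y_l-\tilde y_l| .
\end{equation}
As $|S|\lesssim\delta^{-1}$, we may replace $u$ by $u'$ and $y-\tilde y$ by $\Phi(y)-\Phi(\tilde y)$ in \eqref{eq:st2}, with error $\delta^{-C}\lambda h^{1/2}$. The weight on the left of \eqref{eq:st1} is at least $\eta+(\Gamma\tilde\Gamma)^{1/2}$. Summing \eqref{eq:st1} and subtracting, we get $\eta\|\Phi(y)-\Phi(\tilde y)\|_1\le\delta^{-C}\lambda h^{1/2}$.
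\end{proof}

\section{Multiple diffraction}\label{sec:multiple}

We now derive the self-consistent equation and the kinetic equation together. In this section $y=\diag G$.

\begin{proposition}\label{prop:cavity}
W.o.p., both of the vectors
\begin{equation*}
1-(\calE+S[y])y\qquad\text{and}\qquad\diag\big(G^*(2\eta a+c[y])G\big)-2a\Im y
\end{equation*}
have $\ell^1$ norm at most $\lambda N^{-c}$.
\end{proposition}

\begin{proof}
Fix a lattice for which \eqref{eq:count} and Lemmas~\ref{lem:basic} and~\ref{lem:decouple} hold. Let $r$ denote either vector. Its entries are bounded by $M^C$. Since $|W|\lesssim\lambda M$, it suffices to prove that $\bbE_x\|r\|_2^2\le\lambda N^{-c}$.

\emph{Step 1: removing an arc.} Let $G_j=(\calE+V-V_j)^{-1}$, which does not depend on $x_j$, and let $Q_j=(B+A_jG_jA_j^*)^{-1}$. Then $\|Q_j\|\le\delta^{-1}$ and
\begin{equation}\label{eq:remove}
G=G_j-G_jA_j^*Q_jA_jG_j,\qquad V_jG=A_j^*Q_jA_jG_j .
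\end{equation}
Since $\|A_j\|_2^2\lesssim|W|/N$, we have $\|G-G_j\|_1\le\lambda M^C/N$.

Define $r^{(j)}$ by the same formula as $r$, with $G_j$ and $\diag G_j$ in place of $G$ and $y$. It is bounded by $M^C$ and does not depend on $x_j$. By Lemma~\ref{lem:basic}(a) and \eqref{eq:cont},
\begin{equation}\label{eq:rj}
\|r-r^{(j)}\|_1\le\lambda N^{-c}\quad\text{for every }j .
\end{equation}

Write $Y_j\approx Y_j'$ if $\bbE_x\nn{Y_j-Y_j'}^2\le N^{-c}$. Suppose that the matrices $K_j,K_j'$ have norm at most $M^C$, that $K_j$ does not depend on $x_j$, and that $\|K_j-K_j'\|_1\le\lambda M^C/N$. Then Lemmas~\ref{lem:decouple} and~\ref{lem:basic}(a) give
\begin{equation}\label{eq:rule}
A_jK_jA_j^*\approx F_j(\diag K_j'),
\end{equation}
and both families have $\nn{\cdot}\le M^C$. In particular $A_jG_jA_j^*\approx F_j(y)$, and so $Q_j\approx T_j$, where $T_j=T_j[y]$.

\emph{Step 2: the contribution of an arc.} We have $(\calE+V)G=1$ and
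\begin{equation*}
-i(aG-G^*a)=G^*(2\eta a+iaV-iV^*a)G .
\end{equation*}
Taking diagonals, we find that $r=\sum_jr_j$, where in the two cases respectively
\begin{equation*}
r_j=\diag(V_jG)-S^j[y]y,\qquad r_j=\diag\big(G^*(c^j[y]-iaV_j+iV_j^*a)G\big).
\end{equation*}
We claim that
\begin{equation}\label{eq:claim}
\bbE_x\sum_j|\langle r_j,r^{(j)}\rangle|\le\lambda N^{-c}.
\end{equation}
Let $h_j$ be the complex conjugate of $r^{(j)}$, viewed as a diagonal matrix. In the first case, \eqref{eq:remove} gives
\begin{equation*}
\langle r_j,r^{(j)}\rangle=\tr\big(Q_j\,A_jG_jh_jA_j^*\big)-\tr\big(T_jF_j(yh_j)\big),
\end{equation*}
and \eqref{eq:claim} follows from \eqref{eq:rule} and $Q_j\approx T_j$.

In the second case $h_j$ is real. Put $\rho_j=G_jh_jG_j^*$ and $v^j=\diag(Gh_jG^*)$. By \eqref{eq:remove},
\begin{equation*}
\tr(h_jG^*aV_jG)=\tr\big(Q_j\,A_j\rho_jaA_j^*\big)-\tr\big(A_j\rho_jA_j^*\;Q_j^*\;A_jG_j^*aA_j^*\;Q_j\big).
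\end{equation*}
Apply \eqref{eq:rule} to $\rho_ja$, $\rho_j$ and $G_j^*a$. Then replace $Q_j$ by $T_j$, using Lemma~\ref{lem:basic}(b) in the second term. Up to errors allowed in \eqref{eq:claim}, the right side becomes
\begin{equation*}
\tr\big(T_jF_j(v^ja)\big)-\tr\big(F_j(v^j)\,T_j^*F_j(\bar ya)T_j\big).
\end{equation*}
Multiplying by $i$ and adding the complex conjugate gives exactly
\begin{equation*}
\sum_kv_k^j\,c_k^j[y]=\tr(h_jG^*c^j[y]G).
\end{equation*}
This proves \eqref{eq:claim} in the second case as well.

One point in these replacements needs comment. In the terms linear in $Q_j$, the error $U_j$ from \eqref{eq:rule} is paired with the bounded operator $Q_j$, so we need its trace norm. Let $\Pi_j$ be the spectral projection of $A_jA_j^*$ on $[N^{-c'},\infty)$, where $c'>0$ is small. Its rank is $O(N^{c'-1}|W|)$. We also have $\sum_j\|(1-\Pi_j)A_j\|_2^2\le\lambda N^{-c}$. Indeed, by integration by parts, the functions $f_{jk}$ lie within $O(\lambda^{-\infty})$ of the span of the $O(\lambda/N)$ Fourier modes of frequency at most $4\lambda$ on an interval of length $O(N^{-1})$ containing $\supp\chi_j$. So all but $O(\lambda/N)$ eigenvalues of $A_jA_j^*$ have sum $O(\lambda^{-\infty})$. Now $U_j=A_jK_jA_j^*$ with $\|K_j\|\le M^C$, and therefore
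\begin{equation*}
\sum_j\|U_j\|_1\le\sum_j\|\Pi_jU_j\|_1+\lambda N^{-c}\le\lambda M^CN^{c'/2}\nn{U_j}+\lambda N^{-c}.
\end{equation*}
For $c'$ small enough, this has expectation at most $\lambda N^{-c}$, as required.

\emph{Step 3: summation.} We have
\begin{equation*}
\|r\|_2^2=\sum_j\langle r_j,r^{(j)}\rangle+\sum_j\langle r_j,r-r^{(j)}\rangle,
\end{equation*}
and the first sum is controlled by \eqref{eq:claim}. By \eqref{eq:remove}, the $k$-th entry of $r_j$ is bounded by
\begin{equation*}
M^C\big(N^{-1}+\|A_jG_je_k\|\,\beta_{jk}\big).
\end{equation*}
Here $\beta_{jk}=\|A_je_k\|$ in the first case and $\beta_{jk}=\|A_jaGe_k\|$ in the second, so that $\sum_{j,k}\beta_{jk}^2\le\lambda M^C$. By \eqref{eq:rj}, the term $N^{-1}$ contributes at most $\lambda N^{-c}$ to the second sum. For the other term use H\"older's inequality in $(x,j,k)$ with exponents $4,4,2$, together with \eqref{eq:rj} and the second estimate of Lemma~\ref{lem:decouple}. The resulting bound is
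\begin{equation*}
M^C(\lambda N^{1-c})^{1/4}(\lambda/N)^{1/4}\lambda^{1/2}=\lambda M^CN^{-c/4}.\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:resolvent}
Let $b=(p+\calC)a$. W.o.p.,
\begin{equation}\label{eq:final}
\sum_{k\in\Lambda^*}\big|\eta\,(R(z)^*bR(z))_{kk}-p\,a_k\Im y^\natural_k\big|=o(\lambda),
\end{equation}
where the bound $o(\lambda)$ is deterministic and uniform in $E$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:cavity} gives $\|y-\Phi(y)\|_1\le\lambda N^{-c}$. By Lemmas~\ref{lem:explicit} and~\ref{lem:stable}, it follows that $\|y-y^\natural\|_1\le\lambda M^{-c}$. Split $y-y^\natural$ into $y-\Phi(y)$, which is bounded by $M^Cw$, and $\Phi(y)-y^\natural$, which is bounded by $\delta^{-C}w$. Lemma~\ref{lem:basic}(a), applied to each part, gives $\nn{F_j(|y-y^\natural|)}\le M^{-c}$. Hence by \eqref{eq:cont} and Lemma~\ref{lem:explicit},
\begin{equation*}
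\sum_kw_k\,|c_k[y]-c_k^\natural|\le\lambda M^{-c}.
\end{equation*}

For any vector $h$, \eqref{eq:Ward} gives
\begin{equation}\label{eq:h}
\eta\,\|\diag(G^*hG)\|_1\le\sum_k|h_k|\Im y_k\le\sum_k|h_k|\Im y_k^\natural+\lambda M^{-c}\|h\| .
\end{equation}
So we may replace $c[y]$ by $c^\natural$, and $\Im y$ by $\Im y^\natural$, in the second vector of Proposition~\ref{prop:cavity}, with error $\lambda M^{-c}$. Since $2\eta=pL^{-2}$,
\begin{equation*}
2\eta a+c^\natural=\frac{2\eta}p(b+h),\qquad|h_k|\le o(1)+C\mathbf 1_{|\ep_k|\geq M}.
\end{equation*}
By \eqref{eq:var}, $\sum_k\Im y_k^\natural\lesssim\lambda$ w.o.p., and by \eqref{eq:count} the terms with $|\ep_k|\geq M$ contribute $o(\lambda)$. Thus \eqref{eq:h} proves \eqref{eq:final} with $G$ in place of $R(z)$. Finally, $\eta\|G\|_2^2\lesssim\lambda$ by \eqref{eq:Ward}, so Proposition~\ref{prop:reduce} allows us to replace $G$ by $R(z)$.
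\end{proof}

\section{Proof of Theorem \ref{thm:kinetic}}\label{sec:kinetic}

We now let $E$ vary in $I=[\lambda^2/8,2\lambda^2]$. Let $I'\subset I$ be the set where \eqref{eq:final} holds both for $a$ and for the constant polynomial $1$. In the latter case it says that $\sum_k|\Im R(z)_{kk}-\Im y_k^\natural|=o(\lambda)$. By \eqref{eq:var}, the sum $\sum_k\Im y_k^\natural$ has second moment $O(\lambda^2)$. Hence
\begin{equation*}
\bbE\int_{I\setminus I'}\sum_k\Im y_k^\natural\,dE=O(\lambda^3L^{-\infty}),
\end{equation*}
the expectation being taken over our compact families. Since $\lambda$ runs over powers of $2$, the Borel--Cantelli lemma shows that this integral is almost surely $o(\lambda^3)$.

For $\lambda/2<|k|\le\lambda$, let $S_k^\natural$ be the value of $S^\natural(\omega_k)$ at $E=|k|^2$. Consider the Cauchy density
\begin{equation*}
\varrho_k(E)=\frac1\pi\Im\frac1{|k|^2-E-i\eta+S_k^\natural}.
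\end{equation*}
The function $S^\natural$ varies by $O(\lambda^{-1})$ when $|\ep_k|<2M$. So $\pi^{-1}\Im y_k^\natural-\varrho_k$ is $o(1)$ in $L^1(dE)$, uniformly in $k$. It follows that, on average over these $k$, the density $\varrho_k$ has mass $1-o(1)$ on $I'$ and is close there to $\pi^{-1}\Im R(z)_{kk}$. The latter is also a probability density on $\bbR$. Its mass off $I'$ is therefore $o(1)$ on average. Since $\eta|(R^*bR)_{kk}|\le\|b\|\Im R_{kk}$, we conclude from \eqref{eq:final} that almost surely
\begin{equation}\label{eq:L1}
\int_\bbR\Big|\frac\eta\pi(R(z)^*bR(z))_{kk}-p\,a_k\varrho_k(E)\Big|\,dE\longrightarrow0
\end{equation}
on average over $\lambda/2<|k|\le\lambda$.

We apply this for all rational $p>0$ and for all $a$ in a basis of real spherical harmonics. A diagonal argument yields a set of density one in $\Lambda^*$ along which each of the integrals \eqref{eq:L1} tends to zero. From now on $k\to\infty$ in this set, and $\lambda$ is determined by $\lambda/2<|k|\le\lambda$.

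Each $P_s$ is the orthogonal projection onto the functions invariant under rotations about $\gamma'(s)$. So $\calC$ is nonnegative and preserves each space of spherical harmonics, and every polynomial $b$ has the form $(p+\calC)a$. Put
\begin{equation*}
b_k(t)=\langle b\,e^{-itL^2H}e_k,e^{-itL^2H}e_k\rangle .
\end{equation*}
By Plancherel's theorem,
\begin{equation*}
\frac\eta\pi\int_\bbR(R(z)^*bR(z))_{kk}\,dE=p\int_0^\infty e^{-pt}b_k(t)\,dt .
\end{equation*}
Thus \eqref{eq:L1} gives
\begin{equation}\label{eq:Laplace}
\int_0^\infty e^{-pt}\big(b_k(t)-(e^{-t\calC}b)(\omega_k)\big)\,dt\longrightarrow0\quad\text{for all rational }p>0 .
\end{equation}

Next take $a=1$ and $p=1$ in \eqref{eq:L1}. The function $\pi^{-1}\Im R(z)_{kk}$ is the spectral measure of $e_k$ convolved with the Cauchy density of width $\eta$. Taking Fourier transforms and using $|\Im S_k^\natural|\lesssim L^{-2}$, we find
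\begin{equation*}
|\langle e^{-ihL^2H}e_k,e_k\rangle|\ge1-Ch-o(1),\qquad0\le h\le1 .
\end{equation*}
So $e^{-ihL^2H}e_k$ lies within $O(h^{1/2})+o(1)$ of a unimodular multiple of $e_k$. Consequently $|b_k(t+h)-b_k(t)|\lesssim h^{1/2}+o(1)$, uniformly in $t$. By the Arzel\`a--Ascoli argument, every sequence of the functions $b_k(t)-(e^{-t\calC}b)(\omega_k)$ has a subsequence converging locally uniformly to a bounded continuous function. By \eqref{eq:Laplace} the limit is zero.

Since $\log|k|=L+O(1)$ and the convergence is locally uniform, we may replace $L$ by $\log|k|$. Since $e^{-t\calC}$ is a contraction on continuous functions, the result extends from polynomials to all continuous $b$. This proves Theorem~\ref{thm:kinetic}. \qed

For use below we record another consequence of the case $a=1$. The density $\varrho_k$ has center $|k|^2+O(L^{-1})$ and width $O(L^{-2})$. Hence, along our set of density one,
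\begin{equation}\label{eq:window}
\sum_{m:\,|E_m-|k|^2|\le1}|\langle e_k,\varphi_m\rangle|^2\longrightarrow1 .
\end{equation}

\section{Proof of the Main Theorem}\label{sec:main}

Fix a curve and a lattice for which Theorem~\ref{thm:kinetic} and \eqref{eq:window} hold. Now $\lambda$ is any large real number. Let $\Pi$ and $\Pi_H$ be the spectral projections of $\Delta$ and $H$ on $(-\infty,\lambda^2]$. Let $\varphi_m'$ be the projection of $\varphi_m$ onto the modes with $|k|\le\lambda$ and $||k|^2-E_m|\le1$. Summing \eqref{eq:window} over $|k|^2\le\lambda^2-1$ and using the Weyl law \eqref{eq:Weyl}, we obtain
\begin{equation}\label{eq:proj}
\sum_{E_m\le\lambda^2}\|\varphi_m-\varphi_m'\|^2=o(\lambda^3),\qquad\|\Pi-\Pi_H\|_2^2=o(\lambda^3).
\end{equation}

The norm of an operator of order zero modulo compact operators is the supremum of its principal symbol, and compact operators do not affect the conclusion. By the Stone--Weierstrass theorem it therefore suffices to treat $P=e^{iq\cdot x}b$, where $q\in\Lambda^*$ and $b$ is a real polynomial. If $q=0$, we may assume that $b$ has mean zero. In both cases we must show that
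\begin{equation}\label{eq:goal}
\sum_{E_m\le\lambda^2}|\langle P\varphi_m,\varphi_m\rangle|^2=o(\lambda^3).
\end{equation}

Suppose first that $q\ne0$. By \eqref{eq:proj} we may replace $\varphi_m$ by $\varphi_m'$. Only the modes $k$ with $|k|\le\lambda$ and $||k+q|^2-|k|^2|\le2$ then contribute to the matrix element. They lie in a fixed slab, so there are $O(\lambda^2)$ of them. If $\Pi_q$ is the projection onto these modes, then the sum is at most $\|b\|^2\sum_m\|\Pi_q\varphi_m\|^2=O(\lambda^2)$.

Now suppose that $q=0$. Let $Y=\Pi b$ and $U(t)=e^{-it(\log\lambda)^2H}$. By \eqref{eq:proj} we may replace $P$ by $Y$ in \eqref{eq:goal}. For any $p>0$,
\begin{align*}
\sum_m|\langle Y\varphi_m,\varphi_m\rangle|^2&\le\sum_{m,m'}\frac{p^2\,|\langle Y\varphi_m,\varphi_{m'}\rangle|^2}{p^2+(\log\lambda)^4(E_m-E_{m'})^2}\\
&=p\int_0^\infty e^{-pt}\tr\big(U(t)^*YU(t)Y\big)\,dt .
\end{align*}
By \eqref{eq:proj}, $\|(1-\Pi)U(t)\Pi\|_2^2=o(\lambda^3)$ uniformly in $t$. The trace is therefore
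\begin{equation*}
\sum_{0<|k|\le\lambda}b(\omega_k)\,\langle b\,U(t)e_k,U(t)e_k\rangle+o(\lambda^3).
\end{equation*}
Theorem~\ref{thm:kinetic}, the equidistribution of the directions $\omega_k$, and dominated convergence now give
\begin{equation*}
\limsup_{\lambda\to\infty}\frac1{\calN(\lambda)}\sum_m|\langle Y\varphi_m,\varphi_m\rangle|^2\le\frac p{4\pi}\int_{\bbS^2}b\,(p+\calC)^{-1}b\,d\omega .
\end{equation*}
As $p\to0$, the operator $p(p+\calC)^{-1}$ converges strongly to the projection onto $\ker\calC$. A polynomial in this kernel is invariant under the rotations about every tangent direction of $\gamma$. Rotations about two nonparallel axes generate $SO(3)$, so such a polynomial is constant. Since $b$ has mean zero, the right side tends to zero. This proves \eqref{eq:goal} and the Main Theorem. \qed

\end{document}
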